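\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\gm}{{\mathbf G}_m}
\renewcommand{\O}{{\mathcal O}}
\newcommand{\E}{{\mathcal E}}
\newcommand{\K}{{\mathbf K}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Th}{\operatorname{Th}}
\newcommand{\Kos}{\operatorname{Kos}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\SH}{\mathrm{SH}}
\newcommand{\HH}{\mathrm{H}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmintro}{Theorem}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{remintro}[thmintro]{Remark}
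\numberwithin{equation}{subsection}

\begin{document}
\title{\bf Splitting stably free modules in arbitrary corank\\ and the James numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine all triples $(r,d,j)$ such that every stably free module of rank $r$ on every smooth affine $d$-fold over an algebraically closed field of characteristic $0$ has a free summand of rank $j$. For $j=1$ and $d>r$, this happens if and only if the James number $b_{d-r}$ divides $r-1$. The main tool is an integrality theorem for a family of vector bundles on rational affine varieties. We also use it to show that, over any algebraically closed field, the Euler class fails to detect splitting in every rank $r\geq 2$ and every dimension $d\geq r+3$.
\end{abstract}

\setcounter{tocdepth}{1}
\begin{footnotesize}
\tableofcontents
\end{footnotesize}

\section{Introduction}
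Let $\E$ be a vector bundle of rank $r$ on a smooth affine variety $X$ of dimension $d$. We say that $\E$ \emph{splits} if it has a trivial summand of rank $1$, and we call $d-r$ its \emph{corank}. The question studied in this paper is the following: how far into positive corank does the assumption that the base field is algebraically closed force bundles to split?

Bundles of negative corank always split, by a theorem of Serre \cite{Serre}. Over an algebraically closed field, Murthy \cite{Murthy} showed that the top Chern class is the only obstruction in corank $0$. Morel \cite{Morel} obtained a version over perfect fields, with the Chern class replaced by an Euler class in $H^r(X,\K^{MW}_r(\det\E))$. Murthy's splitting conjecture asserts that, over an algebraically closed field, the top Chern class still suffices in corank $1$. Asok and Fasel proved it for $d=3,4$ in characteristic different from $2$ \cite{AF1,AF2}. Asok, Bachmann and Hopkins proved it for all $d$ in characteristic $0$ \cite{ABH}.

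Stably free modules are the basic test case, since their Chern classes vanish. Over an algebraically closed field of characteristic $0$, they are free in corank at most $1$ by results of Bass, Suslin and Fasel--Rao--Swan \cite{Bass,Suslin,FRS}. Mohan Kumar \cite{MK} constructed non-free examples of prime rank in corank $2$; see \cite{Wendt} for an $\A^1$-homotopical account. Our first result settles the question for stably free modules in every rank and corank. It involves the James numbers
\[
b_1=1,\quad b_2=2,\quad b_3=b_4=24,\quad b_5=b_6=2880,\quad\ldots,
\]
whose definition is recalled in Subsection \ref{ss:james}.

\begin{thmintro}[See Subsection \ref{ss:proofA}]\label{thm:A}
Let $k$ be an algebraically closed field of characteristic $0$, and let $r\geq j\geq 1$ and $d\geq 0$ be integers. Every stably free module of rank $r$ on every smooth affine $k$-variety of dimension $d$ has a free summand of rank $j$ if and only if one of the following holds:
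\begin{enumerate}[i)]
\item $d\leq r+1$;
\item $d=r+2$ and $b_{j+1}$ divides $r+1$;
\item $d\geq r+3$, $j=1$ and $b_{d-r}$ divides $r-1$.
\end{enumerate}
The ``only if'' statement holds in every characteristic.
\end{thmintro}

Thus all stably free modules of rank $r$ and corank $q\geq 1$ split precisely when $r\equiv 1 \bmod b_q$. For example, all those of rank $25$ split in dimension $29$, but not in dimension $30$.

The closest earlier work concerns the universal stably free modules, which live on Stiefel varieties. Raynaud \cite{Raynaud} showed that the universal module $P$ with $P\oplus\O\cong\O^{r+1}$ can have a free summand of rank $j$ only if $b_{j+1}$ divides $r+1$. Gant and Williams proved the converse \cite{GW1,GW2}, and Gant \cite{Gant} obtained non-splitting results for other universal modules. These varieties have dimension at least $2r+1$. The counterexamples needed for Theorem \ref{thm:A} have dimension close to $r$, and topology cannot detect them in general: on a complex affine variety of dimension less than $2r$, a stably free module of rank $r$ is topologically trivial.

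One might hope to extend Murthy's conjecture to all coranks by using Morel's Euler class in place of the top Chern class. Our second result shows that this fails from corank $3$ on, in every rank $r\geq 2$, and that obstructions occur at more and more primes as the corank grows.

\begin{thmintro}[See Subsection \ref{ss:proofB}]\label{thm:B}
Let $k$ be an algebraically closed field of any characteristic, and let $r\geq 2$ and $q\geq 3$. There exist a smooth rational affine $k$-variety $X=Y\times\gm$ of dimension $r+q$, a line bundle $L$ on $X$, and a rank $r$ bundle $\E$ on $X$ with the following properties.
\begin{enumerate}[i)]
\item There is an isomorphism $\E\oplus\O\cong L\oplus\O^r$, and the Euler class of $\E$ in $H^r(X,\K^{MW}_r(L))$ is zero.
\item The bundle $\E$ does not split. More generally, its pullback along the $a$-th power map of $\gm$, for $a\geq 1$, can split only if every prime $p\leq q$ divides $a$.
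\end{enumerate}
\end{thmintro}

All the counterexamples come from one construction. We start with a tower $M$ of projective bundles and remove from $M\times\A^1$ a hypersurface of the kind introduced by Mohan Kumar. The complement $Y$ is affine, yet $K_0(Y)$ remembers $K_0(M)$ modulo any prescribed integer. A summand of a suitable bundle on $Y\times\gm$ then produces an approximate solution of an equation involving an Adams operation. The precision can be made so high that an exact solution must exist, and this forces a quotient of Todd classes to be integral (Theorem \ref{thm:integrality}). For the positive statement in Theorem \ref{thm:A}(iii), we show that the Euler class in stable cohomotopy vanishes, and then destabilize using \cite{ABH}.

\begin{remintro}
Several ideas are borrowed. The use of Todd class integrality to obstruct frames is due to Atiyah and Todd \cite{AT}, and an algebraic argument of this type was given by Mohan Kumar and Nori (see \cite{Swan}). Mandal \cite{Mandal} studies $K_0$ of Mohan Kumar's varieties. Section \ref{sec:euler} adapts classical methods from topology, namely James periodicity \cite{James} and stable cohomotopy Euler classes twisted by the Hopf line bundle \cite{Crabb}.
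\end{remintro}

\begin{remintro}
These results fall short of a splitting criterion for arbitrary bundles of corank at least $2$. The classification is complete only for stably free modules. Its positive half requires characteristic $0$, because we use \cite{FRS}, \cite{GW2} and \cite{ABH}.
\end{remintro}

\subsubsection*{Detailed description of contents}
Section \ref{sec:prelim} states the results we use from the literature and records an identity for Koszul complexes. Section \ref{sec:construction} constructs the bundles and proves the integrality theorem. Section \ref{sec:todd} evaluates the integrality condition in three cases. Section \ref{sec:euler}, which is independent of the two preceding sections, studies the stable Euler class. Section \ref{sec:splitting} deduces Theorems \ref{thm:A} and \ref{thm:B}.

\section{Preliminaries and notation}\label{sec:prelim}
Throughout, $k$ is an algebraically closed field. Its characteristic is arbitrary unless we say otherwise. We identify projective modules with vector bundles, and usually omit pullbacks from the notation. The projective bundle $\PP(W)$ parametrizes lines in $W$, so that $\O(-1)\subset W$.

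\subsection{James numbers}\label{ss:james}
For $q\geq 1$, the integer $b_q$ has only prime factors $p\leq q$, and for these
\[
v_p(b_q)=\max\{\,s+v_p(s) \;:\; 1\leq s\leq (q-1)/(p-1)\,\}.
\]
In particular, $b_q$ divides $b_{q+1}$, and $2^{q-1}$ divides $b_q$.

\begin{thm}[{\cite{AT}}]\label{thm:AT}
For $n\in\Z$, the coefficients of $x,\ldots,x^{q-1}$ in the power series $(-\log(1-x)/x)^n$ are all integers if and only if $b_q$ divides $n$.
\end{thm}

Write $Q_{2n-1}=GL_n/GL_{n-1}$. The standard projection $Q_{2n-1}\to\A^n\setminus 0$ is an $\A^1$-weak equivalence.

\begin{thm}[{\cite{GW2}}]\label{thm:GW}
Suppose $k$ has characteristic $0$ and $1\leq q\leq n$. If $b_q$ divides $n$, then the projection $GL_n/GL_{n-q}\to Q_{2n-1}$ has a section. In that case, every module $P$ over a commutative $k$-algebra $R$ with $P\oplus R\cong R^n$ has a free summand of rank $q-1$.
\end{thm}

\subsection{Small corank}
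\begin{thm}[{\cite{Bass,Suslin,FRS}}]\label{thm:FRS}
Suppose $k$ has characteristic $0$. On a smooth affine $k$-variety of dimension $d$, every stably free module of rank at least $d-1$ is free.
\end{thm}

\subsection{Motivic homotopy theory}
For a smooth $k$-scheme $S$, write $\HH(S)$ and $\SH(S)$ for the unstable and $\PP^1$-stable motivic homotopy categories over $S$. We use the six operations on $\SH$ \cite{Ayoub}. We write $\one$ for the unit and $\Th(W)\in\SH(S)$ for the Thom spectrum of a vector bundle $W$. If $X$ is smooth and affine, then $\Hom_{\HH(k)}(X,BGL_n)$ is the set of isomorphism classes of rank $n$ bundles on $X$ \cite{Morel,AHW}.

The next statement is the motivic Freudenthal suspension theorem, applied to $\A^r\setminus 0$ and its $\PP^1$-suspensions.

\begin{thm}[{\cite{ABH}}]\label{thm:ABH}
If $k$ has characteristic $0$ and $r\geq 3$, then the stabilization map
\[
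\A^r\setminus 0\longrightarrow\Omega^\infty_{\PP^1}\Sigma^\infty_{\PP^1}(\A^r\setminus 0)
\]
induces isomorphisms on $\A^1$-homotopy sheaves in degrees at most $2r-4$.
\end{thm}

\subsection{Koszul complexes and Adams operations}
For a vector bundle $W$, set $\theta(W)=\sum_i[\Lambda^iW^\vee]$. Set $T(w)=(1-e^{-w})/w$, and let $T(W)=\prod T(w_i)$, where the $w_i$ are the Chern roots of $W$. Thus $T(W)$ is the inverse of the Todd class. Let $\psi^2$ denote the second Adams operation, and also the corresponding operator on rational Chow groups, which multiplies $CH^i$ by $2^i$. Since $2T(2w)=(1+e^{-w})T(w)$, we have
\begin{equation}\label{eq:theta}
\ch\theta(W)=2^{\rk W}\,\psi^2(T(W))/T(W).
\end{equation}

Let $S$ be a smooth quasi-projective $k$-scheme, let $W$ be a bundle on $S$, and let $u$ be the coordinate on $\A^1$. Suppose $\sigma$ is a section of $W$ over $S\times\A^1$ with no zeros on $S\times\gm$. Its Koszul complex defines a class $\Kos(\sigma)$ in the group with supports $K_0^{S\times 0}(S\times\A^1)$. By d\'evissage, this group is a free $K_0(S)$-module with generator $\Kos(u)$. Define $\kappa(\sigma)\in K_0(S)$ by
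\[
\Kos(\sigma)=\kappa(\sigma)\cdot\Kos(u).
\]

\begin{lem}\label{lem:koszul}
The class $\kappa(\sigma)$ is compatible with pullback in $S$, and
\[
2\,\psi^2(\kappa(\sigma))=\theta(W)\,\kappa(\sigma).
\]
\end{lem}

\begin{proof}
Koszul complexes are compatible with pullback, which gives the first assertion. Adams operations on $K_0$ with supports are natural and multiplicative. Moreover, $\psi^2$ multiplies the class of the zero section of $W$, that is, the Koszul class of the tautological section, by $\theta(W)$ \cite{Soule,GS}. Pulling back along $\sigma$ gives $\psi^2\Kos(\sigma)=\theta(W)\Kos(\sigma)$. In particular $\psi^2\Kos(u)=2\Kos(u)$. Now apply $\psi^2$ to the equation defining $\kappa(\sigma)$.
\end{proof}

\section{A family of vector bundles and an integrality theorem}\label{sec:construction}
In this section we fix an integer $s\geq 0$ and line bundles $L_1,\ldots,L_r$ on $B=\PP^s$. Put
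\[
V_0=L_1\oplus\cdots\oplus L_r,\qquad V=V_0\oplus\O.
\]
We construct rank $r$ bundles that are stably isomorphic to $V_0$, on affine varieties of dimension $r+s+2$. We also fix a bundle $F$ on $B$, and give a necessary condition for $F$ to be a summand of one of them. The condition lives on the projective bundle $P=\PP(\O\oplus F)$ over $B$.

\subsection{A tower of projective lines}
Set
\[
M=\PP(\O\oplus L_1)\times_B\cdots\times_B\PP(\O\oplus L_r).
\]
Let $D_i\subset M$ be the preimage of the section $\PP(\O)\subset\PP(\O\oplus L_i)$. Its normal bundle is $L_i$. The divisors $D_i$ meet transversally in a subvariety $Z\cong B$ with normal bundle $V_0$. Put $\tau_i=[\O_{D_i}]$, and $\tau_I=\prod_{i\in I}\tau_i$ for $I\subset\{1,\ldots,r\}$. Thus $\tau_{\{1,\ldots,r\}}=[\O_Z]$.

Let $S$ be either $B$ or $P$. By the projective bundle theorem, the $\tau_I$ form a basis of $K_0(M\times_BS)$ over $K_0(S)$. For $\alpha\in K_0(M\times_BS)$, write $\alpha_{\mathrm{top}}\in K_0(S)$ for the coefficient of $\tau_{\{1,\ldots,r\}}$.

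\begin{lem}\label{lem:top}
We have $(\psi^2\alpha)_{\mathrm{top}}=\theta(V_0)\,\psi^2(\alpha_{\mathrm{top}})$.
\end{lem}

\begin{proof}
Since $\O(D_i)$ restricts to $L_i$ on $D_i$,
\[
\psi^2\tau_i=1-[\O(-2D_i)]=(1+[\O(-D_i)])\,\tau_i=(1+[L_i^\vee])\,\tau_i.
\]
Hence $\psi^2$ preserves each summand $K_0(S)\tau_I$, and acts on the top summand as stated.
\end{proof}

\subsection{Removing a hypersurface}
Fix an integer $N\geq 2$ and a closed embedding $M\subset\PP^n$, with homogeneous coordinates $x_0,\ldots,x_n$. Following \cite{MK}, define forms $G_i$ of degree $N^i$ over $k[t]$ by
\[
G_0=x_0,\qquad G_i=G_{i-1}^N-t\,x_i^{N^i}.
\]
Let $H\subset M\times\Spec k[t]$ be the zero locus of $G_n$, and let $Y$ be its complement.

\begin{lem}\label{lem:root}
The element $t$ is an $N$-th power in the residue field of every point of $H$.
\end{lem}

\begin{proof}
Given a point of $H$, let $i$ be the largest index with $x_i\neq 0$ there. Descending from $G_n=0$, we find that $G_i=0$ at this point. Hence $i\geq 1$ and $t=(G_{i-1}/x_i^{N^{i-1}})^N$.
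\end{proof}

In particular $H$ does not contain the generic point. So $Y$ is a smooth rational affine variety of dimension $r+s+1$. Let $K=k(t)$, and let $Y_K\subset M_K$ be the generic fiber of $Y$ over $\Spec k[t]$.

\begin{lem}\label{lem:kernel}
For $S=B$ or $S=P$, the pullback
\[
K_0(M\times_BS)\longrightarrow K_0(Y_K\times_BS)
\]
is surjective, and its kernel is contained in $N\cdot K_0(M\times_BS)$.
\end{lem}

\begin{proof}
The variety $R=M\times_BS$ is an iterated projective bundle. Hence $K_0(R)=K_0(R_K)$ is free of finite rank. The pairing $(\alpha,\beta)\mapsto\chi(\alpha\beta)$ on this group is perfect. Indeed, if $\pi$ is the projectivization of a bundle of rank $m$, the matrix $(\pi_*[\O(i-j)])_{0\leq i,j<m}$ is triangular with ones on the diagonal, and we conclude by induction on the tower.

By localization, the map in the statement is surjective, and its kernel is generated by classes of coherent sheaves supported over $H$. By induction on the dimension of the support, it is generated by the classes $[\nu_*\O_{C}]$, where $\nu:C\to R_K$ is the normalization of an integral closed subscheme lying over $H$.

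By Lemma \ref{lem:root}, the function field of $C$ contains an $N$-th root of $t$. This root is integral over $K$, so it is a global function on the normal scheme $C$. The cohomology groups of any vector bundle on $C$ are therefore vector spaces over $K[w]/(w^N-t)$, which is a field of degree $N$ over $K$. By the projection formula, $\chi([\nu_*\O_C]\,\beta)$ is divisible by $N$ for every $\beta\in K_0(R_K)$. As the pairing is perfect, $[\nu_*\O_C]$ is divisible by $N$.
\end{proof}

\subsection{The bundles $\E_a$}\label{ss:bundles}
Let $A=\O(Y)$, let $Z_Y\subset Y$ be the preimage of $Z$, and let $I\subset A$ be its ideal. Then $I/I^2\cong V_0^\vee|_{Z_Y}$. Lift this isomorphism to a homomorphism $f:V_0^\vee\to I$, which we view as a section of $V_0$ over $Y$. Its image $J$ satisfies $I=J+I^2$. By Nakayama's lemma there is $z\in I$ with $(1-z)I\subset J$. Thus $z$ is idempotent modulo $J$, and
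\[
A/J\cong A/I\times A/(J,1-z).
\]
For $a\geq 1$, consider the section
\[
\sigma_a=\bigl(f,\ z+u^a(1-z)\bigr)
\]
of $V=V_0\oplus\O$ over $Y\times\A^1$. Its second component equals $u^a$ on the first factor of $A/J$, and equals $1$ on the second. So its zero scheme is $Z_Y\times\Spec k[u]/(u^a)$. This has the expected codimension $r+1$, and therefore
\begin{equation}\label{eq:kappa}
\kappa(\sigma_a)=a\,[\O_{Z_Y}].
\end{equation}

Set $X=Y\times\gm$, a smooth rational affine variety of dimension $r+s+2$. The section $\sigma_a$ has no zeros on $X$, and we define
\[
\E_a=V/\O\sigma_a.
\]
As $X$ is affine, $\E_a\oplus\O\cong V$. The bundle $\E_{ab}$ is the pullback of $\E_b$ along the $a$-th power map of $\gm$. The restriction of $\E_a$ to $Y\times\{1\}$ is isomorphic to $V_0$.

\subsection{The integrality theorem}
The group $K_0(P)$ is torsion free, so the Chern character identifies it with a lattice in $CH^*(P)_\Q$. Define
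\[
\gamma=\frac{T(V\otimes\O(1))}{T(V)}\in CH^*(P)_\Q,
\]
where $\O(1)$ is the relative tautological bundle of $P\to B$. Let $g$ be the least positive integer such that $g\gamma\in K_0(P)$.

\begin{thm}\label{thm:integrality}
There is an integer $N\geq 2$ such that the resulting variety $X$ has the following property. For every $a\geq 1$, if $F$ is a direct summand of $\E_a$, then $g$ divides $a$.
\end{thm}

\begin{proof}
We first choose $N$. Write $V(1)=V\otimes\O(1)$, and consider the additive endomorphism
\[
\Delta(\beta)=\theta(V)\,\psi^2(\beta)-\theta(V(1))\,\beta
\]
of $K_0(P)$. By (\ref{eq:theta}), $\Delta(\beta)=0$ if and only if $\beta/\gamma\in CH^*(P)_\Q$ is fixed by $\psi^2$. This means that $\beta/\gamma$ lies in degree $0$, that is, $\beta=\rk(\beta)\gamma$. Consequently, every element of $\ker\Delta$ has rank divisible by $g$. Let $m\geq 1$ annihilate the torsion subgroup of the cokernel of $\Delta$, and take $N=2mg$.

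Now suppose $F$ is a summand of $\E_a$. Since $V\cong\O\sigma_a\oplus\E_a$, there is a subbundle inclusion
\[
(\sigma_a,\varphi):\O\oplus F\longrightarrow V
\]
over $X$. After multiplying $\varphi$ by a power of $u$, we may assume that it extends to a homomorphism over $Y\times\A^1$. The composite $\O(-1)\to\O\oplus F\to V$ is then a section $\sigma$ of $V(1)$ over $(Y\times_BP)\times\A^1$, with no zeros where $u\neq 0$. Along the section $B=\PP(\O)\subset P$, it restricts to $\sigma_a$.

By Lemma \ref{lem:kernel}, we can choose $\alpha\in K_0(M\times_BP)$ having the same image as $\kappa(\sigma)$ in $K_0(Y_K\times_BP)$. Lemma \ref{lem:koszul}, equation (\ref{eq:kappa}) and Lemma \ref{lem:kernel} give
\[
2\psi^2(\alpha)-\theta(V(1))\,\alpha\in N\cdot K_0(M\times_BP),\qquad
\alpha|_M-a[\O_Z]\in N\cdot K_0(M).
\]
Put $\beta=\alpha_{\mathrm{top}}\in K_0(P)$ and take top coefficients. Using Lemma \ref{lem:top} and $2\theta(V_0)=\theta(V)$, we obtain
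\[
\Delta(\beta)=N\delta\ \text{ for some }\delta\in K_0(P),\qquad \rk\beta\equiv a \bmod N.
\]
The class of $\delta$ in the cokernel of $\Delta$ is torsion, so $m\delta=\Delta(\beta')$ for some $\beta'\in K_0(P)$. Then $\beta-2g\beta'$ lies in $\ker\Delta$, so its rank is divisible by $g$. Hence $g$ divides $\rk\beta$. As $g$ also divides $N$, it divides $a$.
\end{proof}

\section{Some computations of Todd classes}\label{sec:todd}
We now apply Theorem \ref{thm:integrality} to three choices of data. Throughout the section, $L$ is the hyperplane bundle of $B$ and $l=c_1(L)$. We write $h$ for the first Chern class of the relative $\O(1)$ on $P$, and put $x=1-e^{-h}\in K_0(P)$. Thus
\[
T(h)^{-1}=-\log(1-x)/x.
\]

\subsection{Several summands in corank two}
\begin{prop}\label{prop:corank2}
Let $r\geq j\geq 1$. If $b_{j+1}$ does not divide $r+1$, there is a stably free module of rank $r$ on a smooth affine $k$-variety of dimension $r+2$ that has no free summand of rank $j$.
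\end{prop}

\begin{proof}
Take $s=0$ and $F=\O^j$. Then $\E_1\oplus\O\cong\O^{r+1}$, $P=\PP^j$, and $K_0(P)=\Z[x]/(x^{j+1})$. We have $\gamma=T(h)^{r+1}$, so $g>1$ by Theorem \ref{thm:AT}. By Theorem \ref{thm:integrality}, $\O^j$ is not a summand of $\E_1$.
\end{proof}

\subsection{One summand in arbitrary corank}
\begin{prop}\label{prop:corankq}
Let $r\geq 1$ and $q\geq 2$. If $b_q$ does not divide $r-1$, there is a stably free module of rank $r$ on a smooth affine $k$-variety of dimension $r+q$ that does not split.
\end{prop}

\begin{proof}
Take $s=q-2$ and $L_1=\cdots=L_r=F=L$. The bundle $\E=\E_1\otimes L^\vee$ satisfies $\E\oplus L^\vee\cong\O^r\oplus L^\vee$. As $X$ is affine, $\E$ is stably free. It splits if and only if $L$ is a summand of $\E_1$. So it suffices to show that $\gamma\notin K_0(P)$.

On $P=\PP(\O\oplus L)$ we have $h(l+h)=0$. If $v$ and $w$ are divisor classes with $vw=0$, then $T(v+w)=T(v)T(w)$, since both sides equal $T(v)+T(w)-1$. Hence $T(l)=T(l+h)T(-h)$. As $T(-h)=e^hT(h)$, we find
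\[
\gamma=\frac{T(l+h)^r\,T(h)}{T(l)^r}=\frac{T(h)}{T(-h)^r}=e^{-rh}\left(\frac{-\log(1-x)}{x}\right)^{r-1}.
\]
The factor $e^{-rh}$ is a unit of $K_0(P)$.

We have $K_0(P)=K_0(B)\oplus xK_0(B)$, and the relation $h(l+h)=0$ gives $x^{i+1}=x(1-e^l)^i$. The classes $(1-e^l)^i$ with $0\leq i\leq q-2$ form a basis of $K_0(B)$. So $1,x,\ldots,x^{q-1}$ is part of a $\Z$-basis of $K_0(P)$, and $x^q=0$. By Theorem \ref{thm:AT}, $\gamma$ lies in $K_0(P)$ if and only if $b_q$ divides $r-1$.
\end{proof}

\subsection{Bundles stably isomorphic to a line bundle}
\begin{prop}\label{prop:bernoulli}
Let $q\geq 3$. Take $s=q-2$, $V_0=L\oplus\O^{r-1}$ and $F=\O$. Then $g$ is divisible by $12$ and by every prime $p\leq q$.
\end{prop}

\begin{proof}
Here $P=B\times\PP^1$ and $h^2=0$, so $K_0(P)=K_0(B)\oplus hK_0(B)$. Writing $\mathsf B_i$ for the Bernoulli numbers, we have
\[
\gamma=\frac{T(l+h)}{T(l)}\,T(h)^r=1+h\,\omega,
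\]
where
\[
\omega=\frac{1}{e^l-1}-\frac1l-\frac r2=-\frac{r+1}{2}+\sum_{i\geq 2}\frac{\mathsf B_i}{i!}\,l^{i-1}.
\]
Thus $g\omega\in K_0(B)$, and the same holds after restriction to any linear subspace of $B$.

On $\PP^1$, Chern characters have integer coefficients, while the coefficient of $l$ in $\omega$ is $1/12$. So $12$ divides $g$. Now let $p\leq q$ be an odd prime. On $\PP^{p-2}$, Chern characters have $p$-integral coefficients. The coefficient $\mathsf B_{p-1}/(p-1)!$ of $l^{p-2}$ is not $p$-integral, by the theorem of von Staudt and Clausen. So $p$ divides $g$.
\end{proof}

\section{The stable Euler class of a stably free module}\label{sec:euler}
In this section $k$ has characteristic $0$. We show that the divisibility condition of Proposition \ref{prop:corankq} forces the Euler class in stable cohomotopy to vanish, and that this suffices for splitting in the range we need.

For a vector bundle $W$ on a smooth $k$-scheme $S$, let $W^\circ$ be the complement of the zero section. The \emph{stable Euler class} $e^{st}(W)$ is the second map in the cofiber sequence
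\[
\Sigma^\infty W^\circ_+\longrightarrow\one\longrightarrow\Th(W)
\]
in $\SH(S)$; see \cite{DJK}. It is multiplicative for direct sums. By a linear homotopy it is induced by any section of $W$, so it vanishes if $W$ has a section without zeros.

\subsection{James periodicity}
\begin{lem}\label{lem:periodicity}
Let $m,b\geq 1$. If $b_{m+1}$ divides $b$, then $\Th(\O(1)^{\oplus b})\simeq\Th(\O^{b})$ in $\SH(\PP^m)$.
\end{lem}

\begin{proof}
We have $b\geq 2^m\geq m+1$. By Theorem \ref{thm:GW}, there are morphisms $v_0,\ldots,v_m:Q_{2b-1}\to\A^b$ that are linearly independent at every point, with $v_0$ the standard projection. The formula $(\lambda,y)\mapsto\sum\lambda_iv_i(y)$ defines a morphism over $\PP^m$
\[
\Phi:\PP^m\times Q_{2b-1}\longrightarrow(\O(1)^{\oplus b})^\circ.
\]
Trivialize $\O(1)$ on a standard chart $U_i\cong\A^m$. Contracting $U_i$ to any of its $k$-points $\lambda$ shows that $\Phi|_{U_i}$ is $\A^1$-homotopic over $U_i$ to the constant family with fiber $\Phi_\lambda$.

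At $(1:0:\cdots:0)$, the fiber of $\Phi$ is the weak equivalence $v_0$. Using the chart $U_0$, we see that the fiber at $(1:\cdots:1)$ is also a weak equivalence. This point lies in every chart. So $\Phi$ is an equivalence over every $U_i$, and hence in $\HH(\PP^m)$. Passing to cofibers of the maps to $\one$ proves the lemma.
\end{proof}

\subsection{Vanishing of the stable Euler class}
\begin{prop}\label{prop:vanishing}
Let $X$ be a smooth $k$-scheme, and let $\E$ be a bundle of rank $r\geq 2$ with $\E\oplus\O^m\cong\O^{r+m}$, where $m\geq 1$. If $b_{m+1}$ divides $r-1$, then $e^{st}(\E)=0$.
\end{prop}

\begin{proof}
Let $\pi:\PP^m_X\to X$ be the projection, and let $i:X\to\PP^m_X$ be the section $(1:0:\cdots:0)$. Consider the bundle
\[
W=\E(1)\oplus\O(1)^{\oplus m}\cong\O(1)^{\oplus(r+m)}
\]
and the Gysin homomorphism
\[
\Gamma:\Hom(\one,i^!\Th(W))=\Hom(i_*\one,\Th(W))\longrightarrow\Hom(\one,\Th(W)),
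\]
given by composition with $\one\to i_*\one$. Since $r+m\geq m+1$, the bundle $W$ has a section without zeros, so $e^{st}(W)=0$. We will identify $i^!\Th(W)$ with $\Th(\E)$ in such a way that $\Gamma(e^{st}(\E))=e^{st}(W)$, and then show that $\Gamma$ is injective.

The section $(\lambda_1,\ldots,\lambda_m)$ of $\O(1)^{\oplus m}$ vanishes exactly along $i$. By localization, it gives a factorization of $e^{st}(\O(1)^{\oplus m})$ through a map
\[
\epsilon:i_*\one\longrightarrow\Th(\O(1)^{\oplus m}).
\]
The adjoint $\one\to i^!\Th(\O(1)^{\oplus m})$ is an equivalence. Indeed, this can be checked on the chart $\rho:\A^m_X\to X$ where $\lambda_0\neq 0$. There it is the unit $\one\to i^!\rho^*\rho_\sharp i_*\one$ of the Thom equivalence $\rho_\sharp i_*$. As Thom spectra are invertible, we obtain
\[
i^!\Th(W)\simeq i^*\Th(\E(1))\otimes i^!\Th(\O(1)^{\oplus m})\simeq\Th(\E).
\]
Under this equivalence, the adjoint of $e^{st}(\E(1))\otimes\epsilon$ is $e^{st}(\E)$. By multiplicativity, $\Gamma(e^{st}(\E))=e^{st}(W)$.

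Let $T_\pi$ be the relative tangent bundle. Lemma \ref{lem:periodicity}, the Euler sequence and purity for $\pi$ give
\[
\Th(W)\simeq\Th(\O(1)^{\oplus(r-1)})\otimes\Th(\O(1)^{\oplus(m+1)})\simeq\Th(\O^r)\otimes\Th(T_\pi)\simeq\pi^!\Th(\O^r).
\]
Since $\pi$ is proper, $\pi^!$ is right adjoint to $\pi_*$. Thus $\Gamma$ is isomorphic to the map obtained by applying $\Hom(-,\Th(\O^r))$ to
\[
\pi_*\one\longrightarrow\pi_*i_*\one=\one.
\]
This last map has a section, namely the unit $\one\to\pi_*\one$. So $\Gamma$ is injective.
\end{proof}

\subsection{Destabilization}
\begin{prop}\label{prop:destabilize}
Let $\E$ be a bundle of rank $r\geq 3$ on a smooth affine $k$-variety $X$ of dimension $d\leq 2r-4$. If $e^{st}(\E)=0$, then $\E$ splits.
\end{prop}

\begin{proof}
Work with motivic spaces over $X$. Let $\mathcal F$ be the fiber of
\[
\Omega^\infty\Sigma^\infty\E^\circ_+\longrightarrow\Omega^\infty\one
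\]
over the section given by the identity of $\one$. The vanishing of $e^{st}(\E)$ says that this identity lifts, so $\mathcal F$ has a global section. The unit of adjunction gives a map $L_{\mathrm{mot}}\E^\circ\to\mathcal F$, where $L_{\mathrm{mot}}$ denotes motivic localization.

Over an open subset on which $\E$ is trivial, a base point of $\A^r\setminus 0$ splits off $\one$ from $\Sigma^\infty\E^\circ_+$. Pullback along a smooth morphism commutes with $L_{\mathrm{mot}}$ and with $\Omega^\infty\Sigma^\infty$. So over this open subset, our map is the pullback from $k$ of the stabilization map of Theorem \ref{thm:ABH}. Its fiber over the global section of $\mathcal F$ is therefore a $(2r-5)$-connected sheaf on the small Nisnevich site of $X$. The topos of this site has homotopy dimension at most $d$ \cite{CM}, which means that every $(d-1)$-connected sheaf has a global section. We conclude that $\E^\circ\to X$ has a section in $\HH(X)$, and hence in $\HH(k)$.

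The pullback of $\E$ to $\E^\circ$ is an extension of a rank $r-1$ bundle by $\O$, and any extension is $\A^1$-homotopic to the split one. So the classifying map of $\E$ factors through $BGL_{r-1}$ in $\HH(k)$. By affine representability, $\E$ splits.
\end{proof}

\section{The splitting problem in higher corank}\label{sec:splitting}
We now assemble the results of Sections \ref{sec:todd} and \ref{sec:euler}.

\subsection{Free summands of stably free modules}\label{ss:proofA}
\begin{proof}[Proof of Theorem \ref{thm:A}]
Write $\mathcal S(r,d,j)$ for the assertion that every stably free module of rank $r$ on every smooth affine $d$-fold has a free summand of rank $j$. Taking products with affine spaces shows that $\mathcal S(r,d,j)$ implies $\mathcal S(r,d',j')$ for all $d'\leq d$ and $j'\leq j$.

Suppose $\mathcal S(r,d,j)$ holds, with $k$ of any characteristic. If $d=r+2$, then $b_{j+1}$ divides $r+1$ by Proposition \ref{prop:corank2}. If $d\geq r+3$, then $b_{d-r}$ divides $r-1$ by Proposition \ref{prop:corankq}, and in particular $24$ divides $r-1$. If in addition $j\geq 2$, then $\mathcal S(r,r+2,2)$ holds, so $24$ also divides $r+1$. This is impossible. Hence one of (i), (ii), (iii) holds.

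Conversely, let $k$ have characteristic $0$, and let $\E$ be stably free of rank $r$ on a smooth affine $d$-fold. We may assume $r\geq 2$, since stably free modules of rank $1$ are free. In case (i), $\E$ is free by Theorem \ref{thm:FRS}. In case (ii), $\E\oplus\O$ is free by the same theorem, and Theorem \ref{thm:GW} provides a free summand of rank $j$.

In case (iii), put $q=d-r\geq 3$. The module $\E\oplus\O^{q-1}$ has rank $d-1$, so it is free by Theorem \ref{thm:FRS}. As $b_q$ divides $r-1$, Proposition \ref{prop:vanishing} with $m=q-1$ gives $e^{st}(\E)=0$. Moreover,
\[
r-1\geq b_q\geq\max(24,2^{q-1})\geq q+3,
\]
so $d=r+q\leq 2r-4$. By Proposition \ref{prop:destabilize}, $\E$ splits.
\end{proof}

\subsection{Failure of the Euler class criterion}\label{ss:proofB}
\begin{proof}[Proof of Theorem \ref{thm:B}]
Take the data of Proposition \ref{prop:bernoulli}, and choose $N$ as in Theorem \ref{thm:integrality}. Then $X=Y\times\gm$ has dimension $r+q$. We take $\E=\E_2$, so that $\E\oplus\O\cong V=L\oplus\O^r$.

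The pullback of $\E$ along the $a$-th power map is $\E_{2a}$. If it splits, then $g$ divides $2a$. By Proposition \ref{prop:bernoulli}, $a$ is then divisible by $6$ and by every odd prime $p\leq q$. This proves (ii).

It remains to show that the Euler class $e(\E_2)$ vanishes. The sections $\sigma_a$ give isomorphisms $\det\E_a\cong L$ that are compatible with the power maps. Localization and homotopy invariance \cite{Morel} give
\[
H^r(Y\times\gm,\K^{MW}_r(L))=H^r(Y,\K^{MW}_r(L))\ \oplus\ [u]\cdot H^r(Y,\K^{MW}_{r-1}(L)),
\]
where the first projection is restriction to $u=1$. The bundle $\E_1$ restricts there to $L\oplus\O^{r-1}$, which splits because $r\geq 2$. Hence $e(\E_1)=[u]\cdot\xi$ for some $\xi\in H^r(Y,\K^{MW}_{r-1}(L))$. By naturality,
\[
e(\E_2)=[u^2]\cdot\xi=[u]\cdot(1+\langle-1\rangle)\,\xi.
\]
The Rost--Schmid complex exhibits $H^r(Y,\K^{MW}_{r-1}(L))$ as a subquotient of a sum of twisted Witt groups $K^{MW}_{-1}(k(y))$, indexed by the points $y$ of codimension $r$. These groups are annihilated by the hyperbolic form $1+\langle-1\rangle$. Therefore $e(\E_2)=0$.
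\end{proof}

\begin{rem}
Suppose $k=\mathbb C$ and $r>q$. Then $X(\mathbb C)$ has the homotopy type of a complex of dimension at most $r+q<2r$. So the bundle of Theorem \ref{thm:B} splits topologically, and hence holomorphically by Grauert's Oka principle. Its failure to split is a purely algebraic phenomenon.
\end{rem}

\end{document}
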